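\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\sv}{\mathsf v}
\newcommand{\Cu}{C_{\rm univ}}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\allowdisplaybreaks

\title{Universal excitation spectrum of two-dimensional boson droplets}
\author{Claude}
\date{Autonomous unpublished manuscript}

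\begin{document}
\maketitle

\begin{abstract}
We determine the excited levels of $N\gg1$ bosons in the plane with a weak short-range attraction, including the limit of point interactions. The $k$-th binding energy, divided by that of the ground state, approaches a universal function of $k/\sqrt N$, uniformly in $k$. Hence the number of bound states grows like $\sqrt N$, if one leaves out an arbitrarily thin window at the continuum threshold. Up to this window, this answers a question of Hammer and Son (Phys.\ Rev.\ Lett.\ 93 (2004)). We also prove that the lowest levels are equidistant, with relative spacing $\Cu/\sqrt N$, where $\Cu\approx3.80$. This is the breathing mode predicted by Petrov.
\end{abstract}

\section{Introduction}

Bosons in a plane bind under an arbitrarily weak attraction. The resulting droplet is much larger than the range of the force, and its binding energies $B_N^{(0)}\ge B_N^{(1)}\ge\dots$ are universal multiples of the two-body binding energy $B_2$. Hammer and Son \cite{HS04} argued that for large $N$ the ground state has the shape of the Townes soliton $Q$, and that $B^{(0)}_{N+1}/B^{(0)}_N\approx8.567$. For $N=3,4$, numerical computations show a single excited state. They asked how many there are when $N$ is large.

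Mean-field theory gives no answer. It is scale invariant and assigns the energy zero to solitons of every size. The size is fixed only by quantum fluctuations, whose effect is smaller than the kinetic energy by a factor $1/N$. Petrov \cite{Pet24} predicted that the size oscillates about its optimal value, which gives the levels
\begin{equation}\label{eq:petrov}
B_N^{(0)}-B_N^{(k)}\approx \Cu\frac{k}{\sqrt N}\,B_N^{(0)},\qquad \Cu=\frac{8\sqrt\pi}{\|xQ\|_2}\approx3.80 .
\end{equation}
In this paper we prove \eqref{eq:petrov}, and we find the limit of the whole spectrum up to the continuum threshold.

The starting point is an idea from BCS theory. Henheik and Lauritsen \cite{HL23}, building on Langmann and Triola \cite{LT23}, split two Birman--Schwinger operators into a logarithmically large part and a regular part. They keep the regular part to all orders and subtract the two eigenvalue equations. The potential then drops out, up to an exponentially small error. We do this for the $N$-body and the two-body equation, with explicit dependence on $N$. The error is so small that every weak interaction can be exchanged for one convenient potential, which is soft enough for Bogoliubov theory.

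\subsection{Mathematical formulation}

\begin{assumption}\label{ass}
The function $v:\R^2\to[0,A]$ is even, $\int v=1$ and $\int|x|^2v\le A$.
\end{assumption}

\subsubsection{Binding energies}
On permutation symmetric functions in $L^2(\R^{2N})$, let
\[
H_N(\lambda)=H_0-\lambda\sum_{i<j}v(x_i-x_j),\qquad H_0=-\sum_{j=1}^N\Delta_j,\qquad\lambda>0 .
\]
Removing the center of mass gives an operator $H_N^{\rm rel}(\lambda)$ on symmetric functions on $\mathcal X=\{X\in\R^{2N}:\sum x_j=0\}$. We write $\mu_0\le\mu_1\le\dots$ for min-max values and set
\[
B_N^{(k)}(\lambda):=-\mu_k\big(H_N^{\rm rel}(\lambda)\big),\qquad B_2:=B_2^{(0)} .
\]
By the HVZ theorem, $B_N^{(k)}\ge B_{N-1}^{(0)}>0$ for $N\ge3$ and all $k$.

\subsubsection{Weak coupling}
For $p\in\mathcal X$ and a pair $\sigma=\{i<j\}$, let $k_\sigma=(p_i-p_j)/\sqrt2$, and let $q_\sigma$ be the orthogonal projection of $p$ onto $\{k_\sigma=0\}$. Given $E\ge0$, put $z=|p|^2+E$ and $z_\sigma=|q_\sigma|^2+E$. Let $\mathfrak K$ be the Hilbert space of permutation invariant families $\xi=(\xi_\sigma(q_\sigma))_\sigma$ of $L^2$-functions. On $\mathfrak K$ define $(Z\xi)_\sigma=z_\sigma\xi_\sigma$ and
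\begin{equation}\label{eq:O}
\ev{\xi,O_E\xi}=\frac1\pi\sum_{\sigma\ne\sigma'}\int_{\mathcal X}\frac{\overline{\xi_\sigma(q_\sigma)}\,\xi_{\sigma'}(q_{\sigma'})}{z}\ud p,\qquad A_E=O_E-\log Z .
\end{equation}
The operator $O_E$ is bounded (Lemma~\ref{lem:schur}). Let $\Lambda_N^{(k)}$ be the max-min values of $A_1$. By scaling, those of $A_E$ are $\Lambda_N^{(k)}-\log E$. Nonnegative trial functions concentrated at $q_\sigma=0$ show that $\Lambda_N:=\Lambda_N^{(0)}\ge0$.

The numbers $\mathsf b_N^{(k)}:=\exp\Lambda_N^{(k)}$ are the binding energies, in units of $B_2$, of the point interaction Hamiltonian of \cite{DFT94}. Our proofs use only \eqref{eq:O}.

\subsubsection{The Townes soliton}
Let $Q$ be the positive radial $H^1$-solution of $-\Delta Q+Q=Q^3$ on $\R^2$. It decays exponentially, together with its derivatives. Put
\[
a_*=\|Q\|_2^2\approx11.70,\qquad \kappa=8\pi/a_*,\qquad u=Q/\sqrt{a_*},\qquad m_2=\|xu\|_2^2 .
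\]
Then $\|\nabla u\|^2=\frac{a_*}2\|u\|_4^4=1$, $e^\kappa\approx8.567$ and $\Cu^2=8\kappa/m_2$. We write $u_{\ell,y}=\ell^{-1}u((\cdot-y)/\ell)$ and $u_\ell=u_{\ell,0}$. We use two classical facts \cite{Wei83,Wei85,Wei86,Kwo89}.
\begin{itemize}
\item[(T1)] If $\|w\|_2=1$, then $\mathcal E(w):=\|\nabla w\|^2-\frac{a_*}2\|w\|_4^4\ge0$. If $w_n\ge0$ are normalized, $\ell_n=\|\nabla w_n\|^{-1}$ and $\ell_n^2\mathcal E(w_n)\to0$, then $\ell_nw_n(y_n+\ell_n\,\cdot)\to u$ in $H^1$ for suitable $y_n$.
\item[(T2)] Let $L_-=1-\Delta-Q^2$, so that $L_-u=0$. Its restriction $D$ to $\mathfrak h=\{u\}^\perp$ satisfies $D\ge c(1-\Delta)$. The compression $L_+$ of $1-\Delta-3Q^2$ to $\mathfrak h$ is nonnegative, and its kernel is spanned by $\partial_1u$, $\partial_2u$ and $u+x\cdot\nabla u$.
\end{itemize}
The Bogoliubov frequencies form the spectrum of $\Omega=(D^{1/2}L_+D^{1/2})^{1/2}$. This operator has a three-dimensional kernel and essential spectrum $[1,\infty)$. Let $\Omega_\perp$ be its restriction to $(\ker\Omega)^\perp$. The min-max values of $\dG(\Omega_\perp)$ on the bosonic Fock space are denoted by
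\[
0=\nu_0<\nu_1\le\nu_2\le\dots\le1,\qquad \nu_j\to1 .
\]

\subsection{Previous mathematical results}

\subsubsection{The ground state}
Dell'Antonio, Figari and Teta \cite{DFT94} constructed the point interaction and proved $\Lambda_N\le CN^2$. Griesemer and Hofacker \cite{GH22} obtained it, for fixed $N$, as a norm resolvent limit of Schr\"odinger operators. The same operator governs the moments of the critical stochastic heat flow \cite{GQT21}, and bounds on their growth are proved in \cite{GN25,LW26}. The closest work is that of Frank and Seiringer \cite{FS26}. They prove $\Lambda_N/N\to\kappa$ and also treat the weak coupling limit of the ground state energy. All levels have the same exponential rate, and by \eqref{eq:petrov} the lowest $\Lambda_N^{(k)}$ differ only at order $N^{-1/2}$. We know of no earlier rigorous result on the excited levels for large $N$.

\subsubsection{Bogoliubov theory}
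Excitation spectra of mean-field Bose gases were derived in \cite{GS13,LNSS15} for a fixed potential and a nondegenerate Hartree minimizer. For attractive gases in the plane with singularly scaled potentials, the leading order of the energy below the critical coupling is treated in \cite{NR20,JV24}. In our problem the coupling is critical, the minimizers form a noncompact manifold, and the Bogoliubov energy diverges.

\subsection{Outline of the paper}
Section~\ref{sec:res} states the results and Section~\ref{sec:proofs} proves them. Four technical lemmas are proved in Appendix~\ref{app}.

\section{Main Result}\label{sec:res}

\subsection{Universality at weak coupling}
Let $\gamma_N=(N\log N)^{1/6}$.

\begin{prop}[Removal of the potential]\label{prop:univ}
Let $v$ satisfy Assumption~\ref{ass}. There are $C,\lambda_0>0$, depending only on $A$, with the following property. If $N\ge3$, $k\ge0$, $\lambda\le\lambda_0$ and
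\[
\delta:=\sqrt{k+1}\,N^2\exp\Big(-\frac{8\pi/\lambda-\Lambda_N}{4\gamma_N}\Big)\le1,
\qquad\text{then}\qquad
\Big|\log\frac{B_N^{(k)}(\lambda)}{B_2(\lambda)}-\Lambda_N^{(k)}\Big|\le C\delta .
\]
Moreover, $|\log B_2(\lambda)+8\pi/\lambda-c_v|\le C\lambda$ for some constant $c_v$ with $|c_v|\le C$.
\end{prop}

The two-body expansion goes back to Simon \cite{Sim76}. What we need is the dependence on $N$: the error is negligible once $8\pi/\lambda$ exceeds $\Lambda_N$ by slightly more than $N^{1/6}$.

\subsection{Universal behavior of the excitation spectrum}
For $b>e^{-\kappa}$ define
\begin{equation}\label{eq:n}
\mathsf n_0(b)=\frac{\sqrt2}{\pi\Cu}\int_\R(1+s-be^s)_+^{1/2}\ud s,\qquad
\mathsf n(b)=\sum_{j\ge0}\mathsf n_0(e^{\kappa\nu_j}b).
\end{equation}
Only finitely many terms are nonzero, since $\mathsf n_0$ vanishes on $[1,\infty)$. The function $\mathsf n$ is continuous and strictly decreasing on $(e^{-\kappa},1]$. Our universal function is its inverse,
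\[
\mathsf f(x):=\inf\{b>e^{-\kappa}:\mathsf n(b)\le x\},\qquad x\ge0 .
\]
It decreases continuously from $\mathsf f(0)=1$ to $e^{-\kappa}$, and $\mathsf f'(0)=-\Cu$.

\begin{thm}[Excitation spectrum of the droplet]\label{thm}
Let $v$ satisfy Assumption~\ref{ass}. The following holds as $N\to\infty$, uniformly in $0<\lambda\le a_*/(N+N^{1/5})$.
\begin{itemize}
\item[(a)] The levels follow the universal curve:
\[
\sup_{k\ge0}\bigg|\frac{B_N^{(k)}(\lambda)}{B_N^{(0)}(\lambda)}-\mathsf f\Big(\frac k{\sqrt N}\Big)\bigg|\longrightarrow0 .
\]
\item[(b)] If $1\le k=k_N=o(\sqrt N)$, in particular if $k\geq1$ is fixed, then
\[
B_N^{(0)}(\lambda)-B_N^{(k)}(\lambda)=\Cu\frac k{\sqrt N}\,B_N^{(0)}(\lambda)\,\big(1+o(1)\big).
\]
\end{itemize}
Both statements also hold for the point interaction, that is, with $\mathsf b_N^{(k)}$ in place of $B_N^{(k)}(\lambda)$.
\end{thm}

\begin{remark}[Number of bound states]
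By (a), the continuum begins at $-(e^{-\kappa}+o(1))B_N^{(0)}$. For every $b>e^{-\kappa}$ there are $(\mathsf n(b)+o(1))\sqrt N$ bound states with binding energy above $bB_N^{(0)}$. Their total number is thus at least $(\mathsf n_0(e^{-\kappa})-o(1))\sqrt N$, where $\mathsf n_0(e^{-\kappa})\approx0.62$. We do not prove an upper bound on the number of eigenvalues within $o(B_N^{(0)})$ of the threshold.
\end{remark}

\begin{remark}[Internal modes]
The terms with $j\ge1$ in \eqref{eq:n} vanish for $b$ near $1$. They vanish identically unless $\Omega$ has an eigenvalue in $(0,1)$. Numerical studies such as \cite{CGNT07} indicate that it has none, in which case $\mathsf n=\mathsf n_0$. We neither prove nor use this.
\end{remark}

\begin{remark}[On the proof]
By Proposition~\ref{prop:univ}, one potential and one coupling for each $N$ suffice. For this model, Bogoliubov theory gives the energy of a droplet of size $\ell$ as $-B_N^{(0)}\ell^{-2}(1+2\log\ell)$, up to $o(B_N^{(0)})$. We then separate the hyperradius, as in the adiabatic method of few-body physics \cite{Mac68}. This leaves a one-dimensional semiclassical problem, and (a) is its Weyl law. For (b), the Bogoliubov error is much too large. However, Proposition~\ref{prop:univ} also applies to perturbed potentials, and this bounds three derivatives of the effective potential. Its curvature therefore converges.
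\end{remark}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:univ}}
In this subsection constants depend only on $A$. We set $s=1/(4\gamma_N)\le1/4$ and $Z_1=\min(Z,1)$.

\subsubsection{Birman--Schwinger principle}
The function $\sv(r)=(2v(\sqrt2r))^{1/2}$ has $L^2$-norm one. Let $(J\Psi)_\sigma=\sv(r_\sigma)\Psi$, where $r_\sigma=(x_i-x_j)/\sqrt2$. Then $J^*J=2\sum_{i<j}v(x_i-x_j)$. After a Fourier transform in the variables orthogonal to $r_\sigma$, the operator $J$ maps into $L^2_{\rm even}(\R^2)\otimes\mathfrak K$. For $E>0$, let $\tau_k$ be the max-min values of $\cT=4\pi J(-\Delta+E)^{-1}J^*$. We have $B_N^{(k)}>E$ if and only if $\tau_k>8\pi/\lambda$. By continuity in $E$,
\begin{equation}\label{eq:BS}
\tau_k=8\pi/\lambda\qquad\text{at }E=B_N^{(k)}(\lambda).
\end{equation}

Write $\cT=G(Z)+\cO$. The diagonal part $G(z)\ge0$ has the kernel $2\sv(r)K_0(\sqrt z|r-r'|)\sv(r')$. The form of $\cO$ is given by \eqref{eq:O}, with $\xi_\sigma$ replaced by
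\[
\xi^\phi_\sigma(k_\sigma,q_\sigma)=\int e^{-ik_\sigma\cdot r}\sv(r)\phi_\sigma(r,q_\sigma)\ud r .
\]
With $|\phi|_\sigma(q)=\|\phi_\sigma(\cdot,q)\|_2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:dom}
|\xi^\phi_\sigma(k,q)|\le|\phi|_\sigma(q),\qquad|\xi^\phi_\sigma(k,q)-\xi^\phi_\sigma(0,q)|\le C\min(1,|k|)\,|\phi|_\sigma(q).
\end{equation}
We have $|K_0(x)+\log(x/2)+\gamma_{\rm E}|\le Cx$, where $\gamma_{\rm E}$ is Euler's constant. Hence there is a Hilbert--Schmidt operator $\mathsf M$ with $\|\mathsf M\|\le C$ such that $G^0(z)=\mathsf M-\log z\,|\sv\rangle\langle\sv|$ satisfies
\begin{equation}\label{eq:G}
\|G(z)-G^0(z)\|\le C\sqrt z\quad(z\le1),\qquad G(z),\,G^0(z)\le C-\log\min(z,1)\quad(z>0).
\end{equation}
We shall compare $\cT$ with
\[
\cT^0=\mathsf M\otimes1+|\sv\rangle\langle\sv|\otimes A_E=G^0(Z)+\cO^0 .
\]
Here $\cO^0$ is defined like $\cO$, but with $\xi_\sigma^\phi(0,q_\sigma)$.

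\subsubsection{A priori bounds on the off-diagonal part}
For $\sigma\ne\sigma'$ we have $|k_\sigma|^2+|k_{\sigma'}|^2\le\frac32|p|^2$, and so
\begin{equation}\label{eq:z4}
z\le4\max(z_\sigma,z_{\sigma'}).
\end{equation}
The next lemma is proved in Appendix~\ref{app:schur}.

\begin{lemma}\label{lem:schur}
For $\alpha\in\{0,1\}$, $E\ge0$ and nonnegative $\xi,\xi'\in\mathfrak K$,
\[
\sum_{\sigma\ne\sigma'}\int_{z_\sigma\le z_{\sigma'}}\Big(\frac{|k_\sigma|^2}z\Big)^\alpha\Big(\frac z{z_\sigma}\Big)^{1/4}\frac{\xi_\sigma\xi'_{\sigma'}}z\ud p\le CN^{1-\alpha/2}\sqrt{\log N}\,\|\xi\|\|\xi'\| .
\]
\end{lemma}

The case $\alpha=0$, together with \eqref{eq:dom} and \eqref{eq:z4}, gives
\begin{equation}\label{eq:diff}
\Lambda_N,\ \|O_E\|,\ \|\cO\|\le CN^2,\qquad|\ev{\phi,(\cO-\cO^0)\phi}|\le CN^2\|Z_1^s\phi\|\|\phi\| .
\end{equation}
The case $\alpha=1$, whose constant is $C\gamma_N^3$, controls localization errors. For a bounded real function $F$ of $Z$,
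\begin{equation}\label{eq:loc}
\big|\ev{F\phi,\cO F\phi}-\operatorname{Re}\ev{F^2\phi,\cO\phi}\big|\le\frac1{2\pi}\sum_{\sigma\ne\sigma'}\int\big(F(z_\sigma)-F(z_{\sigma'})\big)^2\frac{|\phi|_\sigma|\phi|_{\sigma'}}z\ud p,
\end{equation}
and likewise for $\cO^0$ and $O_E$. If $z_\sigma\le z_{\sigma'}$, then $\log(z_{\sigma'}/z_\sigma)\le y:=\log(z/z_\sigma)$, and
\begin{equation}\label{eq:sinh}
y^2\le\frac4{s^2}\sinh^2\frac{sy}2\le64\sinh^2\frac y8\le16\Big(\frac z{z_\sigma}\Big)^{1/4}\frac{|k_\sigma|^2}z .
\end{equation}

\begin{lemma}\label{lem:barrier}
For all $E\ge0$ we have $O_E\le\Lambda_N+C\gamma_N$.
\end{lemma}
\begin{proof}
It suffices to treat $E=0$ and $\xi\ge0$. Take a partition $\sum\chi_n^2=1$ of $\R$ whose supports have length $2\gamma_N$, with $\sum|\chi_n(a)-\chi_n(b)|^2\le C|a-b|^2/\gamma_N^2$. By \eqref{eq:loc}, \eqref{eq:sinh} and Lemma~\ref{lem:schur}, passing to the pieces $\chi_n(\log Z)\xi$ costs at most $C\gamma_N\|\xi\|^2$.

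Each piece is supported in some shell $a\le|q_\sigma|^2\le ae^{2\gamma_N}$. There the kernel of $O_0$ is at most $1+N^{-2}$ times that of $O_{E'}$, where $E'=a/N^2$. By scaling, $O_{E'}\le\Lambda_N+\log(1+|q_\sigma|^2/E')$, which is at most $\Lambda_N+C\gamma_N$ on the shell. Since $\Lambda_N\le CN^2$, the claim follows.
\end{proof}

\subsubsection{Decay at high momenta}
\begin{lemma}\label{lem:agmon}
Let $\mathcal S\in\{\cT,\cT^0\}$ and $\tau'\ge\tau$. If $\|\phi\|=1$ and $\|(\mathcal S-\tau')\phi\|\le e^{-s(\tau-\Lambda_N)}$, then $\|Z_1^s\phi\|\le Ce^{-s(\tau-\Lambda_N)}$.
\end{lemma}
\begin{proof}
Let $F=(e^{\tau-\Lambda_N}Z_1)^s$. By \eqref{eq:dom}, \eqref{eq:G} and Lemma~\ref{lem:barrier}, we have $\tau'-\mathcal S\ge s^{-1}\log F-C\gamma_N$. Also $(F(z_\sigma)-F(z_{\sigma'}))^2\le4F(z_\sigma)F(z_{\sigma'})\sinh^2(sy/2)$. So \eqref{eq:loc}, \eqref{eq:sinh} and Lemma~\ref{lem:schur} give
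\[
\ev{F\phi,(\tau'-\mathcal S)F\phi}\le\|F\phi\|+Cs^2\gamma_N^3\|F\phi\|^2 .
\]
It follows that $\ev{\phi,F^2\log F\,\phi}\le\|F\phi\|+C\|F\phi\|^2$. By Jensen's inequality the left side is at least $\|F\phi\|^2\log\|F\phi\|$. Hence $\|F\phi\|\le C$.
\end{proof}

\subsubsection{Subtracting the two-body equation}
Let $\tau_k^0$ be the max-min values of $\cT^0$. They are nonnegative, because $\mathsf M$ is compact. We claim that
\begin{equation}\label{eq:tau}
|\tau_k-\tau_k^0|\le C\delta',\qquad\delta':=\sqrt{k+1}\,N^2e^{-s(\tau_k-\Lambda_N)} .
\end{equation}
Let $\tau$ be the larger of $\tau_k$ and $\tau_k^0$, and let $\mathcal S$ be the corresponding operator. For small $\eta>0$, choose $k+1$ orthonormal vectors in the spectral subspace $\{\mathcal S\ge\tau-\eta\}$, each of which is an eigenvector up to an error $\eta$ at some level $\tau'\ge\tau$. By Lemma~\ref{lem:agmon}, every unit vector $\phi$ in their span satisfies $N^2\|Z_1^s\phi\|\le C\delta'$.

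Suppose $\mathcal S=\cT^0$. By \eqref{eq:G} and $G\ge0$ we have $G(Z)-G^0(Z)\ge-CZ_1^s$. With \eqref{eq:diff} this gives $\ev{\phi,\cT\phi}\ge\tau-\eta-C\delta'$. Suppose instead $\mathcal S=\cT$, and let $\phi'=\mathbf 1(Z\le1)\phi$. Then $\|\phi-\phi'\|\le\|Z_1^s\phi\|$, so \eqref{eq:G} and \eqref{eq:diff} give $\ev{\phi',\cT^0\phi'}\ge\tau-\eta-C\delta'$. If this bound is positive, then $\phi\mapsto\phi'$ is an injective contraction; otherwise we use $\tau_k^0\ge0$. In all cases \eqref{eq:tau} follows from the max-min principle.

Let $\mathfrak m(a)=\sup\operatorname{spec}(\mathsf M+a|\sv\rangle\langle\sv|)$. This function is convex and nondecreasing, and $\mathfrak m(a)=a+c_v+O(1/a)$ as $a\to\infty$, with $c_v=\ev{\sv,\mathsf M\sv}$. In particular its slope is at least $1/2$ wherever $\mathfrak m\ge C$. The operator $\mathsf M+a|\sv\rangle\langle\sv|$ has at most one eigenvalue above $\|\mathsf M\|$. Thus the parts of $\cT^0$ and of $\mathfrak m(A_E)$ above $\|\mathsf M\|$ are unitarily equivalent. For small $\lambda_0$, \eqref{eq:BS} and \eqref{eq:tau} now give
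\[
8\pi/\lambda=\mathfrak m\big(\Lambda_N^{(k)}-\log B_N^{(k)}\big)+O(\delta).
\]
For two particles, $8\pi/\lambda=\|G(B_2)\|$. By \eqref{eq:G} this implies $B_2\le Ce^{-8\pi/\lambda}$ and
\[
8\pi/\lambda=\mathfrak m(-\log B_2)+O(e^{-4\pi/\lambda}).
\]
This yields the expansion of $B_2$. Since $e^{-4\pi/\lambda}\le\delta$, subtracting the two equations proves the proposition.\qed

\subsection{Choice of the model and a priori bounds}\label{sec:model}
From now on $N$ is large, and
\[
v(x)=\frac2\pi(1+|x|^2)^{-3},\qquad L=N^{2/11},\qquad t=e^{-L},\qquad v_t=t^{-1}v(\cdot/\sqrt t).
\]
If $8\pi/\lambda\ge\Lambda_N+L/2$ and $k\le N$, the error in Proposition~\ref{prop:univ} is smaller than any power of $1/N$. We can therefore fix $\lambda$ so that $B_N^{(0)}(\lambda)=t/\kappa$, and then
\begin{equation}\label{eq:lambda}
8\pi/\lambda=\Lambda_N+L+\log\kappa+c_v+o(1).
\end{equation}
A dilation turns $t^{-1}H_N(\lambda)$ into
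\[
H=H_0-\lambda\sum_{i<j}v_t(x_i-x_j),\qquad\inf\operatorname{spec}H=-1/\kappa .
\]
We write $\lambda(N-1)=a_*(1-\varepsilon)$. For $\ell$ in a compact subset of $(0,\infty)$, a further dilation turns $\ell^2H$ into $H$ with $t/\ell^2$ in place of $t$. The estimates of this subsection hold for that operator too.

A \emph{state} is a normalized symmetric $H^1$-function $\Psi$. We write $\ev\cdot$ for expectations in $\Psi$, $T=\ev{-\Delta_1}$, and $\EE$ for integration against $|\Psi|^2$. Let $\rho_X$ be the empirical measure of the configuration $X$, and let $\|\cdot\|_*$ be the norm of $H^{-3}(\R^2)$. Then $\|\rho_X-\rho_{X'}\|_*\le CN^{-1/2}|X-X'|$.

\subsubsection{Conditioning on a few particles}
The idea of conditioning is borrowed from information-theoretic de Finetti theorems \cite{BH17,NR20}. The following lemma is proved in Appendix~\ref{app:cond}.

\begin{lemma}\label{lem:cond}
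Let $\Psi$ be a state of $n\le N$ particles and let $1\le m\le n/2$. Let $w^2$, with $w\ge0$, be the conditional density of $x_{m+1}$ given $x_1,\dots,x_m$. Then $\EE\|\nabla w\|^2\le T$, $\EE\|\rho_X-w^2\|_*\le Cm^{-1/2}$, and
\[
\ev{v_t(x_1-x_2)}\le\EE\|w\|_4^4+CL^{3/2}m^{-1/2}(T+1).
\]
Moreover, $w^2$ differs from $\EE[\rho_X\,|\,x_1,\dots,x_m]$ by at most $2m/n$ in total variation.
\end{lemma}

With $m=\lfloor n/2\rfloor$ and (T1), we obtain on symmetric functions
\begin{equation}\label{eq:GN}
\sum_{i<j\le n}v_t(x_i-x_j)\le\Big(\frac n{a_*}+CL^{3/2}n^{1/2}\Big)\sum_{j\le n}(1-\Delta_j).
\end{equation}

\subsubsection{Coupling constant and kinetic energy}
The trial state $u^{\otimes N}$ gives $\varepsilon\ge-C/N$. By \eqref{eq:GN} there is $\lambda'=(1-o(1))a_*/N$ with $B_N^{(0)}(\lambda')\le Nt$. Proposition~\ref{prop:univ} and monotonicity in the coupling then give $8\pi/\lambda'\ge\Lambda_N+L-2\log N$. Comparing with \eqref{eq:lambda}, we find
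\begin{equation}\label{eq:eps}
-C/N\le\varepsilon\le o(1).
\end{equation}
Multiplying $\lambda$ by $1+a/N$ thus lowers $8\pi/\lambda$ by $\kappa a+o(1)$. We apply Proposition~\ref{prop:univ} again. For fixed $a\in\R$ and $A$, for large $N$, and for all $\tilde v$ satisfying Assumption~\ref{ass},
\begin{equation}\label{eq:stab}
H_0-(1+a/N)\lambda\sum_{i<j}\tilde v_t(x_i-x_j)\ge-C_Ae^{\kappa a}.
\end{equation}
Take $\tilde v=v$, first with $a=1$ and then with $a=-b$ for fixed $b>0$. For every state we get
\begin{equation}\label{eq:T}
T\le C(\ev H+C),\qquad\ev H\ge-2bT-Ce^{-\kappa b}.
\end{equation}
For $N$ particles we always use Lemma~\ref{lem:cond} with $m=\lfloor N^{10/11}\rfloor$. By \eqref{eq:eps}, \eqref{eq:T} and (T1), states with $\ev H\le C$ satisfy
\begin{equation}\label{eq:MF}
\frac{a_*}2\EE\|w\|_4^4\le\EE\|\nabla w\|^2\le T\le\frac{a_*}2\EE\|w\|_4^4+CN^{-2/11}.
\end{equation}

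\subsubsection{Condensation}
\begin{lemma}\label{lem:BEC}
If a state with $\ev H\le C$ is supported in $\{\|\rho_X-u^2\|_*\le\eta\}$, where $\eta\le1/2$, then
\[
\Big\langle\sum_j(L_-)_j\Big\rangle\le CN(\eta+N^{-1/11})^{1/8}.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cond}, $\|w^2-u^2\|_*\le\eta':=\eta+CN^{-1/11}$ almost surely. Tile $\R^2$ by squares $S$ of area $\eta'^{1/8}$, and let $P$ be the operator that averages over each square. Enclose $\mathbf 1_S$ between two functions that are smoothed on the scale $\eta'^{1/4}$. This gives $|\int_S(w^2-u^2)|\le C\eta'^{1/4}$. Hence $\|P(w^2-u^2)\|_2^2\le C\eta'^{1/8}$ and $\int_Sw^2\le C\eta'^{1/8}$. The Sobolev--Poincar\'e inequality gives
\[
\|(1-P)w^2\|_2^2\le C\sum_S\|\nabla(w^2)\|_{L^1(S)}^2\le C\eta'^{1/8}\|\nabla w\|^2,
\]
and the same holds for $u$. Therefore $\EE\|w^2-u^2\|_2^2\le C\eta'^{1/8}$. Finally, by \eqref{eq:MF},
\[
\ev{(L_-)_1}=T+1-a_*\EE\int u^2w^2\le\frac{a_*}2\EE\|w^2-u^2\|_2^2+CN^{-2/11}.\qedhere
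\]
\end{proof}

\subsection{Bogoliubov theory near a soliton}

\subsubsection{Pinning the soliton}
We remove the three zero modes by a penalty. \emph{Admissible data} consist of a sequence $\ell_N\to\ell\in(0,\infty)$ and real functions $f_0,f_1,f_2$, which may depend on $N$, such that
\[
\int f_au^2=0,\qquad\|f\|:=1+\max_a\|f_a\|_\infty\le C(\log N)^4,\qquad f_au\to g_a\ \text{ in }L^2,
\]
and no nonzero element of $\ker L_+$ is orthogonal to all $g_a$. The penalty is
\[
\cP=\frac1{N\ell_N^2}\sum_a\Big(\sum_jf_a(x_j/\ell_N)\Big)^2 .
\]
A sequence of states is \emph{adapted} to the data if $\ev{H+\cP}\le C$ and the states are supported in $\{\|\rho_X-u_{\ell_N}^2\|_*\le\eta_N\}$, where $\|f\|^{32}\eta_N\to0$.

\begin{lemma}\label{lem:pin}
Let $\Psi_N$ be states with $\limsup\ev H<E<0$. Along a subsequence there are admissible data and adapted states, supported in translates of $\operatorname{supp}\Psi_N$, with $\ev{H+\cP}\le E$.
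\end{lemma}
\begin{proof}
We use the IMS formula in the following form. If $\chi_n$ are symmetric, $\sum\chi_n^2=1$ and $\sum|\nabla\chi_n|^2\le\delta$, then one of the normalized pieces $\chi_n\Psi$ has energy at most $\ev H+\delta$.

\emph{Small scales.} The functional $\mathfrak c(\rho)=\iint e^{-|x-y|^2/r^2}\ud\rho(x)\ud\rho(y)$ is convex, and $|\nabla_X\mathfrak c(\rho_X)|\le C_rN^{-1/2}$. A state supported in $\{\mathfrak c(\rho_X)\ge\frac12\}$ satisfies
\[
\tfrac12-\tfrac1N\le\ev{e^{-|x_1-x_2|^2/r^2}}\le Cr\sqrt T .
\]
By \eqref{eq:T} its energy is positive, if we fix $r$ small enough. At a cost $O(1/N)$ we may therefore assume that $\mathfrak c(\rho_X)\le\frac23$ on the support. Then $\mathfrak c(w^2)\le\frac34$ almost surely.

\emph{Approach to the solitons.} Let $\mathcal M=\{u_{\ell,y}^2:\beta^{-1}\le\ell\le\beta,\ y\in\R^2\}$, with $\beta$ large, and let $\eta>0$. By (T1) there is $c>0$ such that $\mathcal E(w)\ge c\|\nabla w\|^2$ in each of two cases:
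\begin{itemize}
\item $\|\nabla w\|\ge\beta$ and $\mathfrak c(w^2)\le\frac34$;
\item $\beta^{-1}\le\|\nabla w\|\le\beta$ and $\operatorname{dist}_*(w^2,\mathcal M)\ge\eta/2$.
\end{itemize}
Consider pieces with negative energy that are supported in $\{\operatorname{dist}_*(\rho_X,\mathcal M)\ge\eta\}$. By \eqref{eq:MF} we have $\EE\mathcal E(w)\to0$. By Lemma~\ref{lem:cond}, the probability of $\operatorname{dist}_*(w^2,\mathcal M)<\eta/2$ tends to zero. Thus $T\le\beta^{-2}+o(1)$. By \eqref{eq:T} their energy exceeds $E/2$, provided $\beta$ is large, depending on $E$ but not on $\eta$.

For small $\eta$, cover the $2\eta$-neighborhood of $\mathcal M$ by balls of radius $4\eta$, centered on an $\eta$-net of $\mathcal M$ that is periodic in $y$. The cover has bounded overlap, so a subordinate partition costs $C_\eta/N$. We now let $\eta\to0$ slowly, translate, and pass to a subsequence. This gives states with $\limsup\ev H<E$, on whose supports $\|\rho_X-u_\ell^2\|_*\to0$ uniformly, for some fixed $\ell$.

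\emph{Fine localization.} Let $\varphi=(\varphi_0,\varphi_1,\varphi_2)$ be the gradient of $(\ell',y)\mapsto u_{\ell',y}^2$ at $(\ell,0)$. At this point the Jacobian of $(\ell',y)\mapsto\int\varphi\,u^2_{\ell',y}$ is an invertible Gram matrix. Localize $\int\varphi\ud\rho_X\in\R^3$ to cubes of side $W/\sqrt N$, at a cost $CW^{-2}$. By the inverse function theorem, the center of the selected cube is $S_N=\int\varphi\,u^2_{\ell_N,y_N}$ with $(\ell_N,y_N)\to(\ell,0)$. Translate $y_N$ to the origin and put
\[
f_a(x)=W^{-2}\big(\varphi_a(y_N+\ell_Nx)-S_{N,a}\big).
\]
These data are admissible, since $\ker L_+$ is the tangent space of the soliton family. Moreover $\|f\|\le C$, and $\cP\le CW^{-2}$ on the support. It remains to fix $W$ large.
\end{proof}

\subsubsection{The quadratic Hamiltonian}
Fix admissible data. Let $\mathcal F$ be the Fock space over $\mathfrak h$, let $\cN$ be its number operator, and let $\mathcal F^{\le M}=\mathbf 1(\cN\le M)\mathcal F$. Put $\cK=\dG(1-\Delta)$ and $\phi(g)=a(g)+a^*(g)$. One-body operators are understood to be compressed to $\mathfrak h$.

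Let $U$ be the dilation that takes $u_{\ell_N}$ to $u$, followed by the unitary map $\sum_nu^{\otimes(N-n)}\otimes_s\Phi_n\mapsto(\Phi_n)_n$ onto $\mathcal F^{\le N}$ from \cite{LNSS15}. For $\ell_N=1$ and a self-adjoint one-body operator $b$ with $\ev{u,bu}=0$,
\begin{equation}\label{eq:U}
U\sum_jb_j\,U^*=\dG(b)+a^*(bu)\sqrt{N-\cN}+\sqrt{N-\cN}\,a(bu).
\end{equation}
With $K(x,y)=-Q(x)v_{t/\ell_N^2}(x-y)Q(y)$, define
\[
\mathbb H=\dG(D+K)+\frac12\iint K(x,y)(a_x^*a_y^*+a_xa_y)+\sum_a\phi(f_au)^2,\qquad
\mathbb B=\ell_N^{-2}(N\varepsilon+\mathbb H).
\]
The functions
\[
F_0(x)=\frac{|x|^2-m_2}{2\sqrt{m_2}},\qquad (F_1(x),F_2(x))=x
\]
will play a special role. For $\omega>0$, let $\nu_0^\omega\le\nu_1^\omega\le\dots$ be the successive minima, with multiplicity, of the numbers $\nu_i+\omega(2|n|+3)$. Here $i\ge0$, $n\in\mathbb N_0^3$ and $|n|=n_0+n_1+n_2$. The next two lemmas are proved in Appendices~\ref{app:comp} and~\ref{app:quad}.

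\begin{lemma}\label{lem:comp}
Let $M\ge L^3$ and $|\varepsilon|+\|f\|\sqrt{M/N}\le\delta\le1/2$. Then, as forms on $\mathcal F^{\le M}$,
\[
\pm\big(U(H+\cP)U^*-\mathbb B\big)\le C\delta(\cK+L)+CN\varepsilon^2/\delta .
\]
\end{lemma}

\begin{lemma}\label{lem:quad}
There is a constant $e_*$, independent of the data, such that the following holds with $e_N=e_*-\kappa^{-1}(L+2\log\ell)$.
\begin{itemize}
\item[(i)] $c\cK-CL\le\mathbb H\le C(\cK+L)$.
\item[(ii)] If $0\le\theta<1$ and $r_N\to\infty$, then $\mathbb H\ge e_N+\theta\,\dG(\mathbf 1_{|x|\ge r_N})-o(1)$.
\item[(iii)] If $g_a=\omega F_au$ with $\omega>0$, then $\mu_j(\mathbb H)=e_N+\nu_j^\omega+o(1)$ for each $j$.
\end{itemize}
The vectors $g_a$ in (iii) satisfy the nondegeneracy condition for admissible data.
\end{lemma}

\subsubsection{Energy of a soliton of given size}
Define
\[
V(\ell)=-\frac{1+2\log\ell}{\kappa\ell^2},\qquad \Sigma=-\frac{e^{-\kappa}}\kappa .
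\]
For $\nu\in\R$ one computes
\begin{equation}\label{eq:minV}
\min_{\ell>0}\big(V(\ell)+\nu\ell^{-2}\big)=-e^{-\kappa\nu}/\kappa .
\end{equation}

\begin{prop}\label{prop:bog}
Fix admissible data.
\begin{itemize}
\item[(i)] Given $\eta_N$, there are linear maps $\mathcal J$ into $\mathcal F^{\le L^3}$ such that all adapted states satisfy
\[
\|\mathcal J\Psi-U\Psi\|\to0,\qquad \ev{H+\cP}\ge\ev{\mathcal J\Psi,\mathbb B\mathcal J\Psi}-o(1).
\]
\item[(ii)] If $g_a=\omega F_au$, then $\mu_j(H+\cP)\le\mu_j(\mathbb B)+o(1)$ for each $j$.
\item[(iii)] We have $c_N:=N\varepsilon+e_*-(L-1)/\kappa\to0$. Consequently $\ell_N^{-2}(N\varepsilon+e_N)\to V(\ell)$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\chi^2+\tilde\chi^2=1$ be a smooth partition with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Put $\chi_M=\chi(\cN/M)$. Suppose that $0\le\mathbb A\le\mathbb A'$, that $\mathbb A$ changes $\cN$ by at most two, and that $\mathbb A'$ commutes with $\cN$. The localization formula of \cite[Proposition 6.1]{LNSS15} then gives
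\begin{equation}\label{eq:fockims}
\chi_M\mathbb A\chi_M\le\mathbb A+CM^{-2}\mathbb A'.
\end{equation}
Also $\|\chi_M\Phi-\Phi\|^2\le C\ev{\Phi,\cN\Phi}/M$.

(i) Take $\mathbb A=U(H+\cP+1/\kappa)U^*$ and $\mathbb A'=C(\cK+N\|f\|^2)$. By Lemma~\ref{lem:BEC}, adapted states satisfy $\ev\cK\le CN\tilde\eta$, where $\tilde\eta=(\eta_N+N^{-1/11})^{1/8}$. So the error in \eqref{eq:fockims} is $o(1)$ whenever $M\ge L^3=N^{6/11}$.

First let $M_1=N\tilde\eta^{1/2}$ and $\Phi=\chi_{M_1}U\Psi$. Then $\|\Phi-U\Psi\|\to0$, and the energy rises by at most $o(1)$. Apply Lemma~\ref{lem:comp} with $\delta=|\varepsilon|^{1/2}+\|f\|\tilde\eta^{1/4}\to0$, and then Lemma~\ref{lem:quad}(i). This gives
\[
(1+o(1))N\varepsilon+c\ev{\Phi,\cK\Phi}\le CL .
\]
By Lemma~\ref{lem:pin}, every subsequence has a further subsequence along which adapted states exist, for some data. With \eqref{eq:eps} we conclude that $|\varepsilon|\le CL/N$ and $\ev{\Phi,\cK\Phi}\le CL$.

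Now set $\mathcal J\Psi=\chi_{L^3}\Phi$. Again the vector changes by $o(1)$, and the energy rises by at most $o(1)$. Apply Lemma~\ref{lem:comp} with $M=L^3$ and $\delta=N^{-5/22}(\log N)^5$. Both $\delta L$ and $N\varepsilon^2/\delta$ tend to zero, which proves (i).

(ii) Take a $(j+1)$-dimensional space on which $\mathbb B\le\mu_j(\mathbb B)+1/N$. On this space $\cK\le CL$, by Lemma~\ref{lem:quad}. Apply \eqref{eq:fockims} with $\mathbb A=\mathbb B+CL$, $\mathbb A'=C(\cK+L)$ and $M=L^3$. Squared norms change by $O(L^{-2})$, so Rayleigh quotients rise by at most $O(1/L)$. Now use Lemma~\ref{lem:comp} as in (i).

(iii) Note that $\ell^{-2}(N\varepsilon+e_N)=V(\ell)+c_N\ell^{-2}$. Apply Lemma~\ref{lem:pin} to approximate ground states, and then (i) and Lemma~\ref{lem:quad}(ii). By \eqref{eq:minV} this gives $\limsup c_N\le0$. Next apply (ii) with $\ell_N=1$ and truncated, centered versions of $\omega F_a$. This gives $-1/\kappa\le V(1)+c_N+3\omega+o(1)$ for every $\omega>0$. Hence $\liminf c_N\ge0$.
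\end{proof}

\subsection{The spectrum at fixed hyperradius}
Let $\bar x=N^{-1}\sum x_j$ and $R^2=\sum|x_j-\bar x|^2$. Put
\[
\hbar=(Nm_2)^{-1/2},\qquad\ell(X)=\hbar R .
\]
Polar coordinates $(R,\vartheta)$ on $\mathcal X$ give the exact representation
\begin{equation}\label{eq:polar}
H^{\rm rel}\cong-\hbar^2\partial_\ell^2+h(\ell),\qquad
h(\ell)=\frac{\hbar^2}{\ell^2}\mathfrak L-\lambda\sum_{i<j}v_t\big(\ell(\vartheta_i-\vartheta_j)/\hbar\big).
\end{equation}
Here $\mathfrak L=-\Delta_\vartheta+(2N-3)(2N-5)/4$ acts on symmetric functions on the unit sphere of $\mathcal X$.

\subsubsection{Excluding distant particles}
A single distant particle can change $R$ a great deal. We show that this does not happen below the energy $\Sigma$. Fix $Y$ such that $V(\ell)>\Sigma$ for $|\log\ell|\ge Y$, and let $r_N=(\log N)^2$. For $\beta=1,2$, define
\[
\cG_\beta=\Big\{X:\ |\log\ell(X)|\le\beta Y,\ \ \max_j|x_j-\bar x|\le\beta r_N,\ \ \|\rho_X-u^2_{\ell(X),\bar x}\|_*\le\beta N^{-1/5}\Big\}.
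\]

\begin{lemma}\label{lem:good}
States that vanish on $\cG_1$ satisfy $\liminf\ev H\ge\Sigma$.
\end{lemma}
\begin{proof}
Suppose not. Since $\cG_1$ is translation invariant, Lemma~\ref{lem:pin} gives adapted states that vanish on $\cG_1$ and have $\limsup\ev{H+\cP}<\Sigma$. After one more localization, which costs $Cr_N^{-2}$, one of the following two cases holds on the whole support.

\emph{Case 1: $\max|x_j|\ge r_N/4$.} Let $b$ be the indicator function of $\{|x|\ge r_N/(4\ell_N)\}$. Then $N\|bu\|\to0$. By \eqref{eq:U} and Proposition~\ref{prop:bog}(i), we get $\ev{\mathcal J\Psi,\dG(b)\mathcal J\Psi}\ge1-o(1)$. Lemma~\ref{lem:quad}(ii) gives $\liminf\ev{H+\cP}\ge V(\ell)+\theta\ell^{-2}$ for every $\theta<1$. This contradicts \eqref{eq:minV}.

\emph{Case 2: $\max|x_j|\le r_N/2$.} The same bound with $\theta=0$ gives $V(\ell)<\Sigma$, so $|\log\ell|<Y$. For bounded $b$, \eqref{eq:U} implies
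\[
\Big\|\Big(\int b\ud\rho_X-\int b\,u_{\ell_N}^2\Big)U^*\mathcal J\Psi\Big\|\le C\|b\|_\infty N^{-5/22}.
\]
Apply this to $e^{ip\cdot x}$, and integrate the square against $(1+p^2)^{-3}$. Apply it also to $x$ and $|x|^2$, cut off at $|x|=r_N$. It follows that, with probability tending to one in the state $\Psi$,
\[
\|\rho_X-u_{\ell_N}^2\|_*+|\bar x|+|\ell(X)-\ell_N|\le N^{-5/22}(\log N)^5=o(N^{-1/5}).
\]
Such configurations lie in $\cG_1$, which is a contradiction.
\end{proof}

\subsubsection{A priori bounds on the derivatives of $h$}
\begin{lemma}\label{lem:reg}
For $\ell$ in a compact subset of $(0,\infty)$ and $j=1,2,3$, we have $\pm\partial_\ell^jh(\ell)\le C(h(\ell)+C)$, uniformly in $N$.
\end{lemma}
\begin{proof}
For a potential $\tilde v$ write $\tilde v^{(y)}=e^{2y}\tilde v(e^y\,\cdot)$ and
\[
\mathsf k[\tilde v]=\hbar^2\mathfrak L-\lambda\sum_{i<j}\tilde v_t\big((\vartheta_i-\vartheta_j)/\hbar\big).
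\]
Then $e^{2y}h(e^y)=\mathsf k[v^{(y)}]$. The derivatives $\partial_y^jv^{(y)}$ have integral zero and are bounded in modulus by $C_jv^{(y)}$. Hence, for small $c>0$ and bounded $y$, the potentials $\tilde v=v^{(y)}\pm c\,\partial_y^jv^{(y)}$ satisfy Assumption~\ref{ass} with a common $A$. They also satisfy $|\partial_{y'}^2\tilde v^{(y')}|\le C\tilde v$ for $|y'|\le1$. It suffices to prove that $\mathsf k[\tilde v]\ge-C$.

Choose a normalized real $\psi(\ell)$, supported in $|\log\ell|\le\hbar$, with $\|\psi'\|\le C/\hbar$ and $\int\psi^2\ell^{-2}\log\ell\ud\ell=0$. By Taylor's theorem, the average of $\tilde v^{(\log\ell)}$ with weight $\psi^2\ell^{-2}$ is at least $(1-C\hbar^2)\tilde v$. Since $\hbar^2=O(1/N)$, we can fix $a$ such that $(1+a/N)(1-C\hbar^2)\ge1$. Testing \eqref{eq:stab} in the representation \eqref{eq:polar} on $\psi(\ell)\Phi(\vartheta)$ gives $\ev{\Phi,\mathsf k[\tilde v]\Phi}\ge-C\|\Phi\|^2$.
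\end{proof}

In particular $h\ge-C$. By Gronwall's lemma we have, on compact sets,
\begin{equation}\label{eq:gron}
h(\ell')+C\le e^{C|\ell-\ell'|}\big(h(\ell)+C\big).
\end{equation}

\subsubsection{Convergence of the eigenvalues of $h$}
\begin{prop}\label{prop:fiber}
For each $j$, locally uniformly in $\ell\in(0,\infty)$,
\[
\min\{\mu_j(h(\ell)),\Sigma\}\longrightarrow\min\{V(\ell)+\nu_j\ell^{-2},\Sigma\}.
\]
\end{prop}
\begin{proof}
By \eqref{eq:gron}, pointwise convergence suffices. Fix $\ell$ and $\omega>0$. Put
\[
R_\ell=\ell/\hbar,\qquad\zeta=(R-R_\ell,\sqrt N\bar x)\in\R^3,\qquad\cP'=\omega^2\ell^{-4}|\zeta|^2 .
\]
We compute the low-lying spectrum of $H+\cP'$ in two ways.

First, $H+\cP'\cong-\Delta_\zeta+\cP'+h(\ell+\hbar\zeta_0)$. By the IMS formula, restricting to $|\zeta|\le\log N$ changes bounded min-max values by $o(1)$. On this set \eqref{eq:gron} lets us replace $h(\ell+\hbar\zeta_0)$ by $h(\ell)$. So, as long as they stay bounded, the $\mu_j(H+\cP')$ agree up to $o(1)$ with the successive minima of
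\begin{equation}\label{eq:list}
\mu_i(h(\ell))+\omega\ell^{-2}(2|n|+3),\qquad i\ge0,\quad n\in\mathbb N_0^3 .
\end{equation}

Second, let $\pi_N$ be the nearest point projection onto the disc of radius $3r_N/\ell$ about the origin. Take the admissible data $\ell_N=\ell$ and $f_a=\omega F_a\circ\pi_N-c_a$. The centering constants $c_a$ are smaller than any power of $1/N$. On $\cG_2\cap\{|\bar x|\le r_N\}$ the projection is inactive. There, up to the constants $c_a$,
\[
\cP=\omega^2\ell^{-4}\Big(\big(\zeta_0+|\zeta|^2/(2R_\ell)\big)^2+\zeta_1^2+\zeta_2^2\Big).
\]
On $\cG_2\cap\{|\bar x|\ge r_N\}$, all but $o(N)$ particles have $|x_j|\ge r_N/2$, and so $\cP\ge N$. Thus $\cP$ and $\cP'$ both tend to infinity uniformly on $\cG_2\cap\{|\zeta|\ge\log N\}$. They differ by $o(1)$ on
\[
\mathcal D=\cG_2\cap\{|\zeta|\le2\log N\}.
\]
A partition subordinate to $\mathcal D$, $\cG_2\cap\{|\zeta|\ge\log N\}$ and the complement of $\cG_1$ costs $o(1)$. By Lemma~\ref{lem:good}, the quantity $\min\{\mu_j,\Sigma\}$ is therefore the same, up to $o(1)$, for three operators: $H+\cP'$, $H+\cP$, and the Dirichlet restriction of $H+\cP$ to $\mathcal D$.

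States of bounded energy that are supported in $\mathcal D$ are adapted. Proposition~\ref{prop:bog}(i) thus bounds the min-max values of the third operator from below, while part (ii) bounds those of the second from above. With Lemma~\ref{lem:quad}(iii) and Proposition~\ref{prop:bog}(iii) we obtain
\[
\min\{\mu_j(H+\cP'),\Sigma\}\longrightarrow\min\{V(\ell)+\nu_j^\omega\ell^{-2},\Sigma\}.
\]

Pass to a subsequence along which every $\mu_i(h(\ell))$ converges in $(-\infty,\infty]$. Below $\Sigma$, the limit of the list \eqref{eq:list} agrees, with multiplicities, with the same list built from the numbers $V(\ell)+\nu_i\ell^{-2}$. Compare the smallest entries, delete the two corresponding oscillator ladders, and repeat. This proves the claim with $\Sigma-3\omega\ell^{-2}$ in place of $\Sigma$. Finally let $\omega\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm}(a)}

\subsubsection{Counting eigenvalues}
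Fix $b>e^{-\kappa}$ and let $E=-b/\kappa<\Sigma$. Localize in $\ell$ to the regions $|\log\ell|\le2Y$ and $|\log\ell|>Y$, at a cost $O(\hbar^2)$. By Lemma~\ref{lem:good}, the second region carries no spectrum below $\Sigma-o(1)$.

Cut the first region into intervals of length at most $\eta$, and impose Dirichlet or Neumann conditions at their ends. By \eqref{eq:gron}, on each interval $h+C$ lies between $e^{-C\eta}$ and $e^{C\eta}$ times its value at the midpoint. The variables then separate. By Proposition~\ref{prop:fiber}, only boundedly many eigenvalues of $h$ contribute. Letting $N\to\infty$ and then $\eta\to0$, we get
\[
\hbar\,\#\{k:\mu_k(H^{\rm rel})<E\}\longrightarrow\frac1\pi\sum_j\int_0^\infty\big(E-V(\ell)-\nu_j\ell^{-2}\big)_+^{1/2}\ud\ell=\frac{\mathsf n(b)}{\sqrt{m_2}} .
\]
The last equality follows from the substitution $\ell^2=e^{s+\kappa\nu_j}$. Since $\mathsf n$ is continuous and strictly decreasing, we can invert this relation:
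\begin{equation}\label{eq:inv}
\sup_k\big|\max\{-\kappa\mu_k(H^{\rm rel}),e^{-\kappa}\}-\mathsf f(k/\sqrt N)\big|\longrightarrow0 .
\end{equation}

\subsubsection{Return to general potentials}
Since $N\varepsilon^2\to0$, we have $8\pi/\lambda=\kappa(N-1+N\varepsilon)+o(1)$. By \eqref{eq:lambda} and Proposition~\ref{prop:bog}(iii), the sequence $\Lambda_N-\kappa N$ therefore converges.

Now let $v$ and $\lambda$ be as in Theorem~\ref{thm}, while $H$ keeps its meaning from Section~\ref{sec:model}. Then $8\pi/\lambda-\Lambda_N\ge N^{1/5}$ for large $N$. We apply Proposition~\ref{prop:univ} to both models. For $k\le N$ it gives
\begin{equation}\label{eq:transfer}
\frac{B_N^{(k)}(\lambda)}{B_N^{(0)}(\lambda)}=\frac{\mathsf b_N^{(k)}}{\mathsf b_N^{(0)}}+O(N^{-2})=-\kappa\mu_k(H^{\rm rel})+O(N^{-2}).
\end{equation}
It also gives $B_N^{(k)}\ge B_{N-1}^{(0)}=(e^{-\kappa}+o(1))B_N^{(0)}$ for all $k$. Together with \eqref{eq:inv}, this proves (a) for $k\le N$. For $k>N$ it follows by monotonicity in $k$, because $\mathsf f(\sqrt N)\to e^{-\kappa}$. The estimates are uniform in $\lambda$, so the statement for $\mathsf b_N^{(k)}$ follows by letting $\lambda\to0$.\qed

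\subsection{Harmonic approximation: Proof of Theorem~\ref{thm}(b)}
The function $V$ has its unique minimum $-1/\kappa<\Sigma$ at $\ell=1$, and $V''(1)=4/\kappa$. Recall that $\nu_1>0$. By Proposition~\ref{prop:fiber}, on a fixed neighborhood of $1$ the eigenvalue $V_N(\ell):=\mu_0(h(\ell))$ is simple and converges uniformly to $V$. It is separated from the rest of the spectrum by a gap $c>0$ that is independent of $N$.

Let $\Phi(\ell)$ be the positive normalized eigenfunction and $R^\perp$ the reduced resolvent. The operators
\[
(h+C)^{1/2}R^\perp(h+C)^{1/2}\qquad\text{and}\qquad(h+C)^{-1/2}(\partial_\ell^jh)(h+C)^{-1/2},\quad j\le3,
\]
are uniformly bounded, by the gap and by Lemma~\ref{lem:reg}. The Rayleigh--Schr\"odinger formulas therefore give $\|\Phi'\|\le C$ and $|V_N'''|\le C$. By interpolation, $V_N\to V$ in $C^2$. In particular $V_N$ has a minimum at some $\ell_N^*\to1$. For small fixed $\eta$ and $|\ell-1|\le\eta$,
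\begin{equation}\label{eq:harm}
V_N(\ell)-V_N(\ell_N^*)=\frac2\kappa\big(1+O(\eta)\big)(\ell-\ell_N^*)^2 .
\end{equation}

\emph{Lower bound.} Localize to $|\ell-1|\le\eta$ and $|\ell-1|\ge\eta/2$, at a cost $C_\eta\hbar^2$. In the second region the energy is at least $-1/\kappa+c_\eta$, by Proposition~\ref{prop:fiber} and Lemma~\ref{lem:good}. In the first region write $\Psi=\psi\Phi+\Psi^\perp$ with $\psi=\ev{\Phi,\Psi}$. Since $\Phi'\perp\Phi$, we have $|\psi'|\le\|\Psi'\|+C\|\Psi^\perp\|$. For each $\ell$ it follows that
\[
\hbar^2\|\Psi'\|^2+\ev{\Psi,h\Psi}\ge(1-\hbar)\hbar^2|\psi'|^2+V_N|\psi|^2+(V_N+c-C\hbar)\|\Psi^\perp\|^2 .
\]
By \eqref{eq:harm}, the part involving $\psi$ is bounded below by a harmonic oscillator on the line.

\emph{Upper bound.} On functions $\psi\Phi$, the form of $H^{\rm rel}$ is at most that of $-\hbar^2\partial_\ell^2+V_N+C\hbar^2$. Take $\psi$ in the span of the first $k+1$ eigenfunctions of the oscillator given by the upper bound in \eqref{eq:harm}, and cut it off to $|\ell-1|\le\eta$. By the IMS formula the cutoff raises the oscillator energy by at most $C_\eta\hbar^2$. It removes at most a fraction $C_\eta(k+1)\hbar$ of the squared norm.

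Since $\eta$ is arbitrary, the two bounds give, for $0\le k=o(1/\hbar)$,
\[
\mu_k(H^{\rm rel})=V_N(\ell_N^*)+\hbar\sqrt{8/\kappa}\,\big(k+\tfrac12\big)\big(1+o(1)\big).
\]
Subtract the case $k=0$ and multiply by $\kappa$. As $\hbar\sqrt{8\kappa}=\Cu/\sqrt N$, the claim follows from \eqref{eq:transfer}.\qed

\appendix
\section{Additional proofs}\label{app}

\subsection{A weighted Schur test: Proof of Lemma~\ref{lem:schur}}\label{app:schur}
Let $\mathsf K$ be the factor multiplying $\xi_\sigma\xi'_{\sigma'}$, including the indicator function of $\{z_\sigma\le z_{\sigma'}\}$. Put
\[
a=\prod_{l\in\sigma'\setminus\sigma}\Big(\frac{p_l^2}{z_\sigma}+\frac1N\Big),\qquad
b=\min_{j\in\sigma\setminus\sigma'}\Big(\frac{p_j^2}z+\frac1N\Big),\qquad
\mathsf w=\frac ab\Big(\frac{z_\sigma}z\Big)^{1/2}.
\]
By the Cauchy--Schwarz inequality, the sum is at most $\sqrt{S_1S_2}\,\|\xi\|\|\xi'\|$, where
\[
S_1=\sup_{\sigma,q_\sigma}\sum_{\sigma'}\int\mathsf K\mathsf w\ud k_\sigma,\qquad
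S_2=\sup_{\sigma',q_{\sigma'}}\sum_\sigma\int\mathsf K\mathsf w^{-1}\ud k_{\sigma'} .
\]

In $S_1$, the factor $a$ depends only on $q_\sigma$, and $\sum_{\sigma'}a\le6$. We use $p_j$, for $j\in\sigma$, as the integration variable, together with $z\ge\max(z_\sigma,p_j^2)$. This gives
\[
S_1\le C\int_{\R^2}\frac{\min(1,z_\sigma/y^2)^{1/4}}{y^2+z_\sigma/N}\ud y\le C\log N .
\]

In $S_2$ we have $z_{\sigma'}\le z\le4z_{\sigma'}$, by \eqref{eq:z4}. For $j\notin\sigma'$ let $t_j=p_j^2/z_{\sigma'}+1/N$. These numbers depend only on $q_{\sigma'}$, and $\sum t_j\le2$. If $\sigma\setminus\sigma'=\{j\}$, then $(|k_\sigma|^2/z)^\alpha b\le t_j$. If $\sigma=\{i,j\}$ is disjoint from $\sigma'$, then
\[
(|k_\sigma|^2/z)^\alpha b\le(t_i+t_j)^\alpha\min(t_i,t_j)\le2N^{1-\alpha}t_it_j .
\]
The sum of these bounds over $\sigma$ is at most $CN^{1-\alpha}$. Next, for each $\sigma$ and each $y>0$,
\[
\int_{z_\sigma\le y}a^{-1}\ud k_{\sigma'}\le CNy .
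\]
If $a$ has one factor, this follows from $a^{-1}\le N$ and $p_l^2\le y$. If $a$ has two factors, it follows from the Cauchy--Schwarz inequality and $\int(p^2/y+1/N)^{-2}\ud p=\pi Ny$. We split the integral according to $y/2<z_\sigma\le y$, with $y=2^{-n}z_{\sigma'}$ and $n\ge0$. This gives
\[
S_2\le CN^{1-\alpha}\sum_n2^{3n/4}\,2^{-n}N\le CN^{2-\alpha},
\]
and the lemma follows.\qed

\subsection{Proof of Lemma~\ref{lem:cond}}\label{app:cond}
The bound $\EE\|\nabla w\|^2\le T$ is the Hoffmann-Ostenhof inequality \cite{HO77} in the variable $x_{m+1}$. By symmetry, $w^2$ is the conditional expectation of $\delta_{x_j}$ for every $j>m$. This gives the statement on total variation. With $\rho^{(m)}=m^{-1}\sum_{j\le m}\delta_{x_j}$, it also gives
\[
\varsigma:=\rho^{(m)}-w^2=\EE\Big[\frac1m\sum_{j\le m}(\delta_{x_j}-\delta_{x_{m+j}})\,\Big|\,x_1,\dots,x_m\Big].
\]
Exchanging $x_j$ and $x_{m+j}$ preserves $|\Psi|^2$. So the law of the sum is unchanged if we insert independent random signs. Jensen's inequality and the Khintchine--Kahane inequality give, in any Sobolev space $H^{-r}$ with $r>1$,
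\begin{equation}\label{eq:KK}
(\EE\|\varsigma\|^q)^{1/q}\le C\|\delta_0\|\sqrt{q/m},\qquad q\ge2 .
\end{equation}
Given $\rho_X$, the measure $\rho^{(m)}$ is a sample without replacement, so $\EE\|\rho^{(m)}-\rho_X\|_*^2\le C/m$. Together with \eqref{eq:KK}, this bounds $\EE\|\rho_X-w^2\|_*$.

By symmetry and Young's inequality,
\[
\ev{v_t(x_1-x_2)}=\EE\int w^2\,(v_t*\rho^{(m)})\le\EE\|w\|_4^4+\EE\int w^2\,(v_t*\varsigma).
\]
Let $s=1/L$ and $\ev p=(1+p^2)^{1/2}$. Then $|\hat v_t(p)|\le C(1+tp^2)^{-s}\le C\ev p^{-2s}$. For $|p'|\ge|p-p'|$ we have $\ev p^{1-s}\le2\ev{p'}\ev{p-p'}^{-s}$. Young's inequality therefore gives
\[
\|w^2\|_{H^{1-s}}\le C\|w\|_{H^1}\|\ev\cdot^{-s}\hat w\|_1\le C\sqrt L\,\|w\|_{H^1}^2 .
\]
Hence $|\int w^2(v_t*\varsigma)|\le C\sqrt L\,\|w\|_{H^1}^2\|\varsigma\|_{H^{-1-s}}$. We have $\|\delta_0\|^2_{H^{-1-s}}\le CL$. By \eqref{eq:KK} with $q=2L$, the bound $\|\varsigma\|_{H^{-1-s}}\le CL/\sqrt m$ holds outside an event of probability $e^{-2L}$. That event contributes at most $\|v_t\|_\infty e^{-2L}\le Ce^{-L}\le Cm^{-1/2}$.\qed

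\subsection{Proof of Lemma~\ref{lem:comp}}\label{app:comp}
By dilation we may take $\ell_N=1$. Write $H=(1-\varepsilon)H_*+\varepsilon H_0$, where $H_*$ has the coupling $a_*/(N-1)$. As in \cite{BPS21}, let
\[
W(x,y)=-a_*\big(v_t(x-y)-(v_t*u^2)(x)-(v_t*u^2)(y)+\ev{u^2,v_t*u^2}\big).
\]
Since $\|v_t*u^2-u^2\|_\infty\le Ct$, we have $H_*=\sum(L_-)_j+\frac1{N-1}\sum_{i<j}W(x_i,x_j)+O(Nt)$. Using $\int W(x,y)u(y)^2\ud y=0$, we obtain
\begin{align*}
UH_*U^*={}&\dG(D)+\frac{N-\cN}{N-1}\dG(K)+\frac{\mathbb K_4}{N-1}+O(Nt)\\
&+\Big(\mathbb K_2\frac{\sqrt{(N-\cN)(N-\cN-1)}}{N-1}+\mathbb K_3\frac{\sqrt{N-\cN}}{N-1}+\text{h.c.}\Big),
\end{align*}
where
\[
\mathbb K_2=\tfrac12\iint K\,a_x^*a_y^*,\qquad\mathbb K_3=\iint W\,u(y)\,a_x^*a_y^*a_x,\qquad\mathbb K_4=\tfrac12\iint W\,a_x^*a_y^*a_xa_y .
\]
We have $|W|\le C(v_t(x-y)+1)$. Since $M\ge L^3$, applying \eqref{eq:GN} in each sector gives
\[
\iint|W|\,a_x^*a_y^*a_xa_y\le CM\cK\qquad\text{on }\mathcal F^{\le M}.
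\]
This bounds $\mathbb K_4$. As $\int|W|u(y)^2\ud y\le C$, the Cauchy--Schwarz inequality bounds the cubic terms by $C\sqrt{M/N}\,\cK$.

Next, $\|K\|\le C$. From $Q(1-\Delta)^{-1}Q\le C(1-\Delta)^{-1}$ we get $\Tr K(1-\Delta)^{-1}K\le CL$. The Cauchy--Schwarz inequality and the commutation relations then give
\begin{equation}\label{eq:pair}
|\ev{\Phi,\mathbb K_2\Phi'}|\le C\|\cK^{1/2}\Phi\|\,\|(\cN+L)^{1/2}\Phi'\| .
\end{equation}
So replacing the $\cN$-dependent factors in the quadratic terms by $1$ costs $C(M/N)(\cK+L)$. Dropping the factor $1-\varepsilon$ costs $C|\varepsilon|(\cK+L)$.

Finally, \eqref{eq:U} with $b=-\Delta-1$ gives $\pm\varepsilon(UH_0U^*-N)\le|\varepsilon|\cK+\delta\cN+CN\varepsilon^2/\delta$. With $b=f_a$ it gives
\[
\Big\|\Big(N^{-1/2}U\sum_jf_a(x_j)U^*-\phi(f_au)\Big)\Phi\Big\|\le C\|f\|\sqrt{M/N}\,\|(\cN+1)^{1/2}\Phi\|
\]
for $\Phi\in\mathcal F^{\le M}$. Since $\|f_au\|\le C$, the penalty differs from $\sum\phi(f_au)^2$ by at most $C\delta(\cN+1)$.\qed

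\subsection{Proof of Lemma~\ref{lem:quad}}\label{app:quad}
\emph{Diagonalization.} We use the following standard result \cite{GS13,NNS16,Der17}. Let $D'\ge c>0$ and $K'$ be real and self-adjoint, with $K'$ of trace class and $D'+2K'\ge cD'$. Then $\dG(D'+K')+\frac12\iint K'(a^*a^*+aa)$ is unitarily equivalent to $\dG(\Omega')+E'$ for a constant $E'$, where $\Omega'^2=D'^{1/2}(D'+2K')D'^{1/2}$. In its ground state, $\phi$ has covariance $D'^{1/2}\Omega'^{-1}D'^{1/2}$.

Apply the Feynman--Hellmann formula along $\tau K'$, $0\le\tau\le1$, and write $\Omega'^{-1}=\frac2\pi\int_0^\infty(\Omega'^2+s^2)^{-1}\ud s$. This yields
\begin{equation}\label{eq:trace}
E'=\frac1{2\pi}\int_0^\infty\Tr\big(\log(1+X_s)-X_s\big)\ud s,\qquad X_s=2\Pi_s^{1/2}K'\Pi_s^{1/2},\quad\Pi_s=\frac{D'}{D'^2+s^2}.
\end{equation}
Note that $1+X_s\ge\min(c,1)$.

The operator $\mathbb H-\theta\,\dG(\mathbf 1_{|x|\ge r_N})-\sum\|f_au\|^2$ has this form, with
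\[
D'=D-\theta\mathbf 1_{|x|\ge r_N},\qquad K'=K+2\sum_a|f_au\rangle\langle f_au| .
\]
The positivity conditions hold for large $N$, with $c$ independent of $N$. To see this, let $\psi_N\in\mathfrak h$ be normalized in $H^1$ and converge weakly to $\psi$. By Rellich's theorem,
\[
\liminf\ev{\psi_N,(D'+2K')\psi_N}\ge\ev{\psi,L_+\psi}+4\sum_a|\ev{g_a,\psi}|^2+(1-\theta)(1-\|\psi\|_{H^1}^2)>0 .
\]
The same argument applies to $D'$.

\emph{Proof of (i).} The upper bound follows from \eqref{eq:pair}. For the lower bound, use \eqref{eq:trace} with $D'=(1-c')D$ and $c'>0$ small. Since
\begin{equation}\label{eq:ab}
\int_0^\infty\frac{ab\ud s}{(a^2+s^2)(b^2+s^2)}=\frac\pi{2(a+b)},
\end{equation}
we get $\mathbb H-c'\dG(D)\ge-C\int\|X_s\|_{\rm HS}^2\ud s\ge-C\Tr K'D^{-1}K'\ge-CL$.

\emph{The logarithmic divergence.} Let $\Pi_s^0=\operatorname{Re}(1-\Delta-is)^{-1}$. Extend $D'$ by zero on $u$. Then $\Pi_s=\operatorname{Re}(D'-is)^{-1}$, and $D'-(1-\Delta)$ is uniformly bounded. By the resolvent identity for $s\ge1$, and by $\Pi_s\le C(1-\Delta)^{-1}$ for $s\le1$,
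\[
\|Q\Pi_s^0Q\|_{\rm HS}\le C(1+s)^{-1/2},\qquad\|Q(\Pi_s-\Pi_s^0)Q\|_{\rm HS}\le C(1+s)^{-3/2}.
\]
Both $\|X_s\|$ and the trace norm of the finite rank part of $X_s$ are at most $C/(1+s)$. Expanding the logarithm to second order, we find
\[
\big|\Tr\big(\log(1+X_s)-X_s\big)+2\Tr(\Pi_s^0K\Pi_s^0K)\big|\le C(1+s)^{-2}.
\]
For fixed $s$, the operator $X_s$ converges in Hilbert--Schmidt norm as $N\to\infty$. Indeed, $(1-\Delta)^{-1/2}Q$ lies in the fourth Schatten class, while $\Pi_s^{1/2}(1-\Delta)^{1/2}$ and convolution with $v_{t/\ell_N^2}$ converge strongly. The limit corresponds to $D'=D$ and $K'=-Q^2+2\sum|g_a\rangle\langle g_a|$.

By dominated convergence and \eqref{eq:ab}, the quantity
\begin{equation}\label{eq:ren}
E'+\sum_a\|f_au\|^2+\tfrac12\ev{K,(2-\Delta_{\R^4})^{-1}K}_{L^2(\R^4)}
\end{equation}
has a limit, which depends only on the $g_a$. We factor out the finite rank part of the limiting determinant and use $\int_0^\infty\Pi_s\ud s=\pi/2$ on $\mathfrak h$. This shows that the limit equals a constant plus
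\[
I(g)=\frac1{2\pi}\int_0^\infty\log\det\Big(\delta_{ab}+4\ev{g_a,(L_++s^2D^{-1})^{-1}g_b}\Big)\ud s\ \ge0 .
\]
Let $t'=t/\ell_N^2$. In the last term of \eqref{eq:ren} we may replace $Q(x)Q(y)$ by $Q(\frac{x+y}2)^2$, as this changes $K$ by $O(\sqrt t)$ in $L^2(\R^4)$. With unitary Fourier transforms, the term becomes
\[
\frac12\iint\frac{|\widehat{Q^2}(P)|^2\,|\hat v(\sqrt{t'}k)|^2}{2+P^2/2+2k^2}\ud k\ud P=\frac{\|Q\|_4^4}{16\pi}\log\frac1{t'}+\text{const}+o(1).
\]
Here $\|Q\|_4^4/(16\pi)=1/\kappa$. Thus, for a suitable $e_*$, the ground state energy of $\mathbb H-\theta\,\dG(\mathbf 1_{|x|\ge r_N})$ is $e_N+I(g)+o(1)$. This proves (ii).

\emph{Proof of (iii).} We have $D(F_au)=-(\Delta F_a)u-2\nabla F_a\cdot\nabla u$, and by (T2) these three functions span $\ker L_+$. Moreover,
\[
\ev{F_au,DF_bu}=\int\nabla F_a\cdot\nabla F_b\,u^2=\delta_{ab}.
\]
This proves the nondegeneracy. It also shows that the $D^{1/2}F_au$ form an orthonormal basis of $\ker\Omega$. For $g_a=\omega F_au$ we therefore get
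\[
I(g)=\frac3{2\pi}\int_0^\infty\log(1+4\omega^2/s^2)\ud s=3\omega .
\]
For $\theta=0$, the operator $\Omega'^{-2}$ converges in norm to $(\Omega^2+4\omega^2P_{\ker\Omega})^{-1}$, where $P_{\ker\Omega}$ is the orthogonal projection. Hence the min-max values of $\dG(\Omega')$ converge to those of $\dG(2\omega\mathbf 1_{\mathbb C^3}\oplus\Omega_\perp)$. These are $\nu_j^\omega-3\omega$.\qed

\end{document}
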